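\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BP}{\mathbb P}
\newcommand{\CC}{\mathcal C}
\newcommand{\CF}{\mathcal F}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CS}{\mathcal S}
\newcommand{\CX}{\mathcal X}
\newcommand{\eorb}{e_{\mathrm{orb}}}

\begin{document}

\title[Nodal rational curves on K3 surfaces]{Nodal Rational Curves on All but Finitely Many K3 Surfaces of Each Genus}
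\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and Statement of Results}

We show that a K3 surface need not be general in order to contain nodal rational curves. Let $\CF_g$ be the moduli space of pairs $(X,L)$, where $X$ is a complex K3 surface and $L$ is a primitive ample class with $L^2=2g-2$. A \emph{nodal rational curve} is an integral curve of geometric genus zero whose singularities are all ordinary nodes.

\begin{thm}\label{t1}
Fix $g\ge 2$ and $m\ge 1$. There are a finite set $Z\subset\CF_g$ and an integer $M$ such that, for every $(X,L)\in\CF_g\setminus Z$, one of the linear series $|nL|$ with $m\le n\le M$ contains a nodal rational curve.
\end{thm}

\begin{cor}\label{c1}
Let $X$ be a complex projective K3 surface which cannot be defined over $\overline\BQ$, and let $L$ be any ample class on $X$. Then for infinitely many $n$, the series $|nL|$ contains integral nodal curves of every geometric genus from $0$ to $n^2L^2/2+1$. In particular, $X$ contains infinitely many nodal rational curves.
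\end{cor}

Chen constructed nodal rational curves in every $|nL|$ on a general K3 surface of genus $g\ge3$ \cite{C1}, and he proved that all rational curves in $|L|$ on a general K3 surface are nodal \cite{C2}. The existence result was extended in \cite{CGL2} to the general members of certain lattice polarized families. If arbitrary singularities are allowed, no genericity is needed: after the work of Bogomolov--Hassett--Tschinkel \cite{BHT} and Li--Liedtke \cite{LL}, Chen--Gounelas--Liedtke \cite{CGL1} showed that every complex projective K3 surface has infinitely many rational curves. Those proofs give no control of the singularities. To our knowledge, the surfaces with no nodal rational curve in any $|nL|$ were only known to form a proper closed subset of the $19$-dimensional space $\CF_g$. By Theorem \ref{t1} this subset is finite.

Two questions are left open. We do not know whether $Z$ can be taken empty (see Remark \ref{r1}). Nor do we prove the conjecture that \emph{all} rational curves on a very general K3 surface are nodal \cite[(4.14)]{DS}.

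As in \cite{MM}, we obtain our curves by smoothing reducible curves on a surface with a larger Picard group. As in \cite{BL} and \cite{C2}, we use the singular fibers of elliptic fibrations as components. The difference is that we must work over an arbitrary curve in $\CF_g$, so we can neither pick the special surface nor assume that it is general in any family. We will find on every such curve a surface with two elliptic pencils $|F|$ and $|F'|$ such that $F+F'$ is a multiple of $L$. We then join three singular fibers from each pencil into a tree and smooth it.

These fibers may have cusps, and they may be tangent to each other to any order. The number of tangencies can be of the order of $d=F\cdot F'$. What saves us is that each leaf of the tree can be attached in at least $d/2$ ways. Moving a leaf displaces the two components involved at order $t$, their neighbors at order $t^2$, and the others at higher order. Moreover, the displacements at the first two orders vanish nowhere. It follows that a typical tangency survives in only a fraction $O(1/d^2)$ of the trees, and some tree gets rid of all of them.

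Everything below is over $\BC$, and neighborhoods are analytic unless we say otherwise.

\section{Specialization of K3 Surfaces}\label{s2}

Let $\CX\to\Delta$ be a smooth family of K3 surfaces over the disk, with a line bundle $L$ which is primitive and ample on every fiber $X_t$. We identify all the groups $H^2(X_t,\BZ)$ with one lattice $\Lambda$, and we choose nonzero holomorphic $2$-forms $\sigma_t$ on $X_t$ depending holomorphically on $t$. We assume that the period $[\sigma_t]\in\BP(\Lambda_\BC)$ is not constant.

\begin{defn}\label{d1}
A fiber $X_{t_0}$ is \emph{split of level $k$} if it has divisor classes $F$ and $F'$ such that
\begin{enumerate}
\item $F+F'=2kL$;
\item $|F|$ and $|F'|$ are elliptic pencils all of whose members are integral;
\item the function $F\cdot\sigma_t$ has a simple zero at $t_0$.
\end{enumerate}
We then put $d=F\cdot F'=2k^2L^2$.
\end{defn}

\begin{prop}\label{p1}
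The family $\CX$ has split fibers of arbitrarily large level.
\end{prop}

\begin{prop}\label{p2}
Suppose that $X_{t_0}$ is split of level $k$ and that $d\ge5000$. Then for all $t\ne t_0$ close to $t_0$, the series $|6kL|$ on $X_t$ contains a nodal rational curve.
\end{prop}

Let us deduce the main results from these two statements.

\begin{proof}[Proof of Theorem \ref{t1}]
Let $C\in|nL|$ be a nodal rational curve on $X$. It has $\dim|nL|$ nodes, and the tangent space of $|nL|$ at $C$ is $H^0(\omega_C)$. A section of $\omega_C$ which vanishes at every node is a regular form on $\BP^1$, hence zero. So the smoothing parameters of the nodes are local coordinates on $|nL|$ at $C$. By the implicit function theorem, $C$ extends to a nodal rational curve on every small deformation of $(X,L)$.

Thus the set $U_n\subset\CF_g$ of pairs with a nodal rational curve in $|nL|$ is open. It is also constructible, and so it is Zariski open. Put
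\begin{equation}
Z_m=\CF_g\setminus\bigcup_{n\ge m}U_n .
\end{equation}
This set is Zariski closed, and by Noetherianity finitely many $U_n$ already give the same union.

Suppose that $Z_m$ is infinite. Then its preimage in the local deformation space of one of its points contains a nonconstant holomorphic disk. By the local Torelli theorem we obtain a family $\CX$ as above, with all fibers in $Z_m$. By Propositions \ref{p1} and \ref{p2}, some fiber lies in $U_{6k}$ with $6k\ge m$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Write $L=lL_0$ with $L_0$ primitive. We will see in Section \ref{s5} that the level in Proposition \ref{p1} can be required to be divisible by $l$. So the argument above shows that the complement in $\CF_g$ of $\bigcup_{n\ge m}U_{nl}$ is finite for every $m$. This complement is stable under $\Aut(\BC)$, and hence its points are defined over $\overline\BQ$. Therefore $(X,L_0)\in U_{nl}$ for infinitely many $n$. Since the nodes of a nodal rational curve can be smoothed independently, all the other genera occur as well.
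\end{proof}

Section \ref{s3} contains the choice of the six fibers and two local lemmas. Proposition \ref{p2} is proved in Section \ref{s4} and Proposition \ref{p1} in Section \ref{s5}. A count of lattice points used in Section \ref{s5} is carried out in Appendix \ref{apdx}.

\section{Preliminaries}\label{s3}

\subsection{Choice of Six Fibers}

\begin{lem}\label{l1}
Let $S$ be a split fiber with $d\ge5000$. There are distinct singular members $A_0,A_1,A_2\in|F|$ and $B_0,B_1,B_2\in|F'|$ such that for all $i$ and $j$,
\begin{enumerate}
\item $A_i$ and $B_j$ are both smooth at every point of $A_i\cap B_j$;
\item $A_i$ and $B_j$ meet transversely in at least $d/2$ points.
\end{enumerate}
\end{lem}

\begin{proof}
A singular member of either pencil is a rational curve with one node or one ordinary cusp. Since $e(S)=24$, each pencil has at least $12$ singular members. Take $12$ from each. Each of the $12$ singular points on the members of $|F'|$ lies on only one member of $|F|$. So we can pick $A_0,A_1,A_2$ containing at most three of these points in total. Discard the members of $|F'|$ whose singular point lies on some $A_i$, and those which pass through the singular point of some $A_i$. At least six remain, and any three of them satisfy (1).

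We derive (2) from (1) by the orbifold Bogomolov--Miyaoka--Yau inequality, which is used in the same way for arrangements of conics in \cite{DJP}. Let $D=\sum a_iD_i$ be an effective $\BQ$-divisor such that $(S,D)$ is log canonical. Since $K_S=0$, Langer's theorem \cite[Theorem 0.1]{La} says that
\begin{equation}\label{e:bmy}
\frac{D^2}{3}\le e(S)-\sum_i a_i\,e(D_i\setminus\Sing D)
+\sum_{p\in\Sing D}\bigl(\eorb(p;S,D)-1\bigr),
\end{equation}
where $\Sing D$ is the singular locus of the support of $D$. The local numbers $\eorb$ are at most $1$. At a point where $D$ consists of two smooth branches with coefficient $1/4$, the local number is $9/16$ if the branches are transverse, and $1/2$ if they are tangent to any order (\cite[Sec. 7--9]{La}; see also \cite[Table 4]{DP}).

Take $D=(A_i+B_j)/4$. It has multiplicity at most $1/2$ everywhere, so it is log canonical. Suppose that $A_i\cap B_j$ consists of $\nu$ points, of which $\tau$ are transverse. The smooth locus of a singular fiber has Euler number $0$ or $1$. So both $A_i\setminus\Sing D$ and $B_j\setminus\Sing D$ have Euler number at least $-\nu$, and \eqref{e:bmy} gives
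\[
\frac{d}{24}\le 24+\frac{\nu}{2}-\frac{7\tau}{16}-\frac{\nu-\tau}{2}=24+\frac{\tau}{16}.
\]
Hence $\tau\ge 2d/3-384\ge d/2$.
\end{proof}

\subsection{A Lemma on Critical Values}

We will work after a base change $t=\zeta^N$. Orders of vanishing are normalized by $\ord t=1$, and $o(1)$ refers to the limit $\zeta\to0$ through positive real values.

\begin{lem}\label{l2}
Let $f$, $u$ and $\psi$ be holomorphic functions of $(x,\zeta)$ near the origin of $\BC^r\times\BC$. Suppose that $f(x,0)$ has an isolated critical point at $x=0$, with value $0$ and Milnor number $\mu$, and that $u(x,0)=1$. Put $\tilde f=uf+t^m\psi$, where $mN$ is a positive integer. For small $\zeta$, the critical values $v_1,\dots,v_\mu$ of $f(\cdot,\zeta)$ and $\tilde v_1,\dots,\tilde v_\mu$ of $\tilde f(\cdot,\zeta)$ can be numbered so that
\begin{equation}\label{e:cv}
\tilde v_i=(1+o(1))\,v_i+t^m\bigl(\psi(0,0)+o(1)\bigr).
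\end{equation}
\end{lem}

\begin{proof}
Fix a small $\zeta$ and let $f_\lambda=f+\lambda(\tilde f-f)$. The critical scheme of these functions is finite and flat of degree $\mu$ over the disk $|\lambda|<2$, and it lies within $o(1)$ of $x=0$. So over $0\le\lambda\le1$ we can follow the critical points along $\mu$ continuous paths $x(\lambda)$, which are analytic outside a finite set. Let $v(\lambda)=f_\lambda(x(\lambda))$. At $x(\lambda)$ we have $f=(v-\lambda t^m\psi)/(1+\lambda(u-1))$. Since this point is critical,
\[
\frac{dv}{d\lambda}=(u-1)f+t^m\psi=o(1)\,v+t^m\bigl(\psi(0,0)+o(1)\bigr)
\]
uniformly in $\lambda$. Integrating this linear equation gives \eqref{e:cv}.
\end{proof}

\subsection{Some Facts on Double Points}\label{s3:3}

Let $C_0=\{G_0=0\}$ be a reduced curve on a K3 surface $S$ with $2$-form $\sigma_0$. For $H\in H^0(\CO_S(C_0))$ put
\begin{equation}
\eta(H)=\Res\frac{H\sigma_0}{G_0}.
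\end{equation}
This is a meromorphic $1$-form on the normalization of $C_0$. It is regular over the smooth locus, and it vanishes on a component if and only if $H$ does.

Suppose that $C_0$ is given near $p$ by $y^2=x^r$, where $r$ is even or $r=3$. There $\eta(H)$ is a unit times $H\,dx/y$. Consequently,
\begin{enumerate}
\item[D1.] $\eta(H)$ is regular over $p$ if $H\in(y,x^{\lfloor r/2\rfloor})$;
\item[D2.] if $r=2$, then $\eta(H)$ has at most simple poles over $p$, with opposite residues;
\item[D3.] if $r=3$ and $H\in(y,x^2)$, then $\eta(H)$ has a zero over $p$.
\end{enumerate}

The miniversal deformation of the singularity is $y^2=P(x)$, where $P=x^r+c_{r-2}x^{r-2}+\dots+c_0$. Let $\Sigma_p\subset\BC^{r-1}$ be the set of $P$ which are squares if $r$ is even, and the set of $P$ with a multiple root if $r=3$. Its codimension is $\delta_p=\lfloor r/2\rfloor$. The next lemma is an easy case of the description of the tangent cone of the equigeneric locus in \cite{DH}.

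\begin{lem}\label{l3}
If $P=x^r+\zeta^jQ(x)+O(\zeta^{j+1})$ is a holomorphic arc in $\Sigma_p$ and $j>0$, then $x^{\delta_p}$ divides $Q$.
\end{lem}

\begin{proof}
If $r$ is even, then $P=(x^{r/2}+\zeta^jQ_1+\cdots)^2$ for a polynomial $Q_1$, so $Q=2x^{r/2}Q_1$. If $r=3$, then $4c_1^3+27c_0^2=0$ and $c_1=O(\zeta^j)$, so $c_0=o(\zeta^j)$.
\end{proof}

\section{Proof of Proposition \ref{p2}}\label{s4}

We may assume that $t_0=0$. Let $S=X_0$, choose six fibers as in Lemma \ref{l1}, and put
\begin{equation}
C_0=A_0+A_1+A_2+B_0+B_1+B_2\in|6kL|.
\end{equation}
The singularities of $C_0$ are the nodes or cusps of the six components and the points of $A_i\cap B_j$. If $A_i$ and $B_j$ meet at $p$ with multiplicity $I_p$, then $C_0$ is given there by $y^2=x^{2I_p}$. We call $p$ a \emph{tangency} if $I_p\ge2$. We have
\begin{equation}\label{e:delta}
\sum_p\delta_p=9d+6\quad\text{and}\quad\dim|6kL|=9d+1.
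\end{equation}

\subsection{Smoothing a Tree}

Fix a transverse point $z\in A_0\cap B_0$. For $i=1,2$, fix $d/2$ transverse points of $A_i\cap B_0$ and $d/2$ transverse points of $A_0\cap B_i$. A \emph{tree} is a quadruple $\theta=(a_1,a_2,b_1,b_2)$ of these points, with
\[
a_i\in A_i\cap B_0\quad\text{and}\quad b_i\in A_0\cap B_i.
\]
There are $(d/2)^4$ trees. The \emph{necks} of $\theta$ are the five points $z,a_1,a_2,b_1,b_2$. If we normalize $C_0$ away from the necks, we get a tree of six copies of $\BP^1$. In it $A_0$ meets $B_0$, the leaves $A_1,A_2$ hang on $B_0$, and the leaves $B_1,B_2$ hang on $A_0$.

After shrinking $\Delta$, choose sections $G^{(0)},\dots,G^{(9d+1)}$ of $6kL$ on $\CX$ which restrict to a basis on each fiber, such that $G_0=G^{(0)}|_S$ defines $C_0$. The curves close to $C_0$ on the fibers of $\CX$ are then the zero loci on $X_t$ of
\begin{equation}
G=G^{(0)}+\sum_{i\ge1}h_iG^{(i)} .
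\end{equation}
They are parameterized by a smooth germ $\CP$ of dimension $9d+2$, with coordinates $t$ and $h_i$. We identify a tangent vector $(\dot t,\dot h)$ having $\dot t=0$ with the section $H=\sum\dot h_iG^{(i)}|_S$. If $H\ne0$, then $\eta(H)\neq0$.

For each singular point $p$ of $C_0$, let $\kappa_p$ be a map from $\CP$ to the miniversal base which induces the family of curves near $p$. Up to a unit, $d\kappa_p(H)$ is the class of $H$ modulo $(y,x^{r-1})$. Let
\begin{equation}
V_\theta=\bigcap\kappa_p^{-1}(\Sigma_p),
\end{equation}
where $p$ runs over the singular points which are not necks of $\theta$. By \eqref{e:delta}, $\dim V_\theta\ge(9d+2)-(9d+1)=1$. So $V_\theta$ contains a nonconstant holomorphic arc through the origin. We call such an arc a \emph{smoothing of $\theta$}.

\begin{lem}\label{l4}
Along a smoothing, $t$ is not identically zero and $h_i=O(t)$ for all $i$.
\end{lem}

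\begin{proof}
Otherwise the leading term of the arc is a nonzero tangent vector $H$ with $\dot t=0$. By Lemma \ref{l3} and D1, $\eta(H)$ is regular except over the necks. By D2 it is a section of the dualizing sheaf of a tree of smooth rational curves. Hence it is zero, a contradiction.
\end{proof}

We now choose one smoothing for every tree, and parameterize all of them so that $t=\zeta^N$ for a common $N$. For a given tree, we write $G$ for the equation, $\CC$ for the total space over the $\zeta$-disk, and $C_t$ for the fiber. By Lemma \ref{l4},
\begin{equation}\label{e:vel}
G=G^{(0)}+tH+o(t),
\end{equation}
where $H$ is a linear combination of the $G^{(i)}$, $i\ge1$, with constant coefficients.

\begin{lem}\label{l5}
Near each neck, $\CC$ is given in suitable coordinates by $uv=s(\zeta)$ with $\ord s=1$. For small $\zeta\ne0$, $C_t$ is an integral rational curve.
\end{lem}

\begin{proof}
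The Morse lemma gives an equation $uv=s(\zeta)$. At the other singular points of $C_0$, the family can be normalized simultaneously. This is clear where there are two branches. At a cusp the family is $y^2=(x-2c)(x+c)^2$ with $c$ holomorphic in $\zeta$, and we use $x=w^2+2c$, $y=w(w^2+3c)$. We obtain a flat family of curves $\widetilde C_t$ whose central fiber is the tree. So $\widetilde C_t$ is a connected nodal curve of arithmetic genus zero.

Fix a neck. The circle $|u|=|v|$ on $\widetilde C_t$, which is a point if $s=0$, cuts this curve into two halves. Close up one half with the disk
\[
D=\{\,v=(s/|s|)\,\bar u,\ |u|^2\le|s|\,\}\subset X_t ,
\]
which is again a point if $s=0$. As $t\to0$, the resulting $2$-cycle tends to the union of the components on one side of the neck. So its class is $iF+jF'$, and the shape of the tree shows that $i-j=\pm1$. The form $\sigma_t$ vanishes on $C_t$, and $(F+F')\cdot\sigma_t=0$. Therefore
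\[
\pm F\cdot\sigma_t=\int_D\sigma_t=(c_0+o(1))\,s
\]
for a constant $c_0\ne0$. Now Definition \ref{d1}(3) gives $\ord s=1$. In particular, $\widetilde C_t\cong\BP^1$ for $\zeta\neq0$.
\end{proof}

\subsection{Moving a Leaf}

Let $\theta\ne\theta'$ be two trees, and use primes for the objects attached to $\theta'$. The integral curves $C_t$ and $C'_t$ are distinct, because near a neck of $\theta$ which is not a neck of $\theta'$ the first is smooth and the second is singular. For a component $R$ of $C_0$, let $m_R$ be the order of vanishing of $G'|_\CC$ along $R$, with $\ord t=1$ as usual. Put
\begin{equation}
\lambda_R=\bigl(t^{-m_R}G'|_\CC\bigr)\big|_R\cdot\Res\frac{\sigma_0}{G_0}.
\end{equation}
This is a nonzero meromorphic $1$-form on the normalization $\BP^1$ of $R$, regular over the smooth locus of $C_0$. On $\CC$ we have $G'=G'-G$. So by \eqref{e:vel}, $m_R\ge1$. Equality holds if and only if $\eta(H'-H)$ is nonzero on $R$, and in that case this form is $\lambda_R$.

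The form $\lambda_R$ is the leading term of the normal displacement from $C_t$ to $C'_t$. Indeed, let $p$ be a singular point of $C_0$ with two branches which is a neck of neither tree. Choose coordinates $(x,y,t)$ on $\CX$ centered at $p$ in which both branches are graphs over the $x$-axis. A branch belonging to $R$ extends to a branch $y=\alpha(x,\zeta)$ of $\CC$ and to a branch $y=\alpha'(x,\zeta)$ of $\CC'$. For $x\ne0$ we have $G'(x,\alpha)=(\partial_yG_0+o(1))(\alpha-\alpha')$. Comparing power series in $\zeta$, we get
\begin{equation}\label{e:disp}
\alpha'-\alpha=t^{m_R}\psi(x,\zeta)\quad\text{and}\quad\lambda_R=(\text{unit})\cdot\psi(x,0)\,dx,
\end{equation}
where $\psi$ is holomorphic at the origin. In particular, $\lambda_R$ is regular over $p$.

\begin{lem}\label{l6}
Suppose that $\theta$ and $\theta'$ differ only in the point $a_i$. For $R=A_i$ and $R=B_0$, we have $m_R=1$, and $\lambda_R$ has simple poles at $a_i$ and $a_i'$ and no other zeros or poles. For the other four components, $m_R>1$. The same holds with $b_i,B_i,A_0$ in place of $a_i,A_i,B_0$.
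\end{lem}

\begin{proof}
Let $p$ be a singular point of $C_0$ which is a neck of neither tree. Apply Lemma \ref{l3} to the images of the two smoothings under $\kappa_p$ and subtract. By D1, $\eta=\eta(H'-H)$ is regular over $p$. So by D2, $\eta$ is a section of the dualizing sheaf of a nodal curve with six rational components and six nodes. The only cycle in its dual graph is formed by $A_i$ and $B_0$, joined at $a_i$ and $a'_i$. By the residue theorem, $\eta$ vanishes on the other four components, and it is determined by its residue at $a_i$.

By Lemma \ref{l5}, $\kappa_{a_i}$ has order exactly $1$ on the first smoothing. On the second it vanishes identically. Hence $H'\ne H$ and $\eta\ne0$. A form on $\BP^1$ with exactly two simple poles has no zeros.
\end{proof}

To go to the next order we have to deal with the cusps. Let $p$ be a cusp of $C_0$, and let $f$ be $G$ written in a fixed trivialization near $p$. The function $f(\cdot,\zeta)$ has two critical points near $p$, counted with multiplicity. One critical value is $0$, since $C_t$ is singular near $p$. Call the other one $v(\zeta)$. It is holomorphic in $\zeta$, being the sum of the critical values. We say that $\theta$ has \emph{sign} $+$ at $p$ if $v\equiv0$ or if the leading coefficient of $v$ has argument in $[0,\pi)$, and sign $-$ otherwise. There are at most six cusps, so there are at most $64$ systems of signs.

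\begin{lem}\label{l7}
Suppose that $\theta$ and $\theta'$ differ only in the point $a_2$ and have the same sign at every cusp. Then $m_{A_0}=m_{A_1}=2$, and $m_{B_1},m_{B_2}\ge3$. Moreover, $\lambda_{A_0}$ and $\lambda_{A_1}$ have no zeros.
\end{lem}

\begin{proof}
First we show that $\lambda_R$ is regular over a cusp $p\in R$. Since $\CO_{\CC,p}/(\zeta)$ is a domain, $f'$ is divisible by $t^{m_R}$ in $\CO_{\CC,p}$. So $f'=uf+t^{m_R}\psi$ with $u$ and $\psi$ holomorphic, and $u=1$ for $\zeta=0$. By D1 it is enough to see that $c=\psi(p,0)$ is zero. Suppose that it is not. Lemma \ref{l2} matches the critical values $\{0,v\}$ of $f$ with the critical values $\{0,v'\}$ of $f'$, and it cannot match $0$ with $0$. Thus
\[
v'=t^{m_R}(c+o(1))\quad\text{and}\quad0=(1+o(1))v+t^{m_R}(c+o(1)).
\]
Then $v$ and $v'$ have opposite leading coefficients, contrary to our assumption.

Together with \eqref{e:disp}, this shows that for $R=A_0,A_1,B_1,B_2$, the form $\lambda_R$ can have poles only at the necks $z,a_1,b_1,b_2$.

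Next let $p$ be a neck of $\theta$ joining $R$ to $R'$. We claim that
\begin{equation}\label{e:neck}
\ord_p\lambda_R\ge m_{R'}-m_R-1 .
\end{equation}
This is the usual inequality from the theory of limit linear series \cite{EH}. To prove it, write $\CC$ as $uv=s$, with $u$ a coordinate on $R$, and expand
\[
G'|_\CC=\sum_{j\in\BZ}f_j(\zeta)u^j=\sum_{j\in\BZ}f_j(\zeta)s^jv^{-j}.
\]
Since $\ord s=1$, we have $m_R=\min(\ord f_j)$ and $m_{R'}=\min(\ord f_j+j)$. On $R$, the form $\Res(\sigma_0/G_0)$ is a unit times $du/u$. So if $\ord_p\lambda_R=j-1$, then $\ord f_j=m_R$, and hence $m_{R'}\le m_R+j$. This is \eqref{e:neck}.

Now we use that a $1$-form on $\BP^1$ has degree $-2$. For $j=1,2$, the only pole of $\lambda_{B_j}$ is $b_j$. So
\[
-2\ge\ord_{b_j}\lambda_{B_j}\ge m_{A_0}-m_{B_j}-1,
\]
that is,
\begin{equation}\label{e:leaf}
m_{B_j}\ge m_{A_0}+1 .
\end{equation}
By \eqref{e:neck} applied in the other direction, $\lambda_{A_0}$ is regular at $b_1$ and $b_2$.

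So for $R=A_0$ and $R=A_1$, the only pole of $\lambda_R$ is the neck $p$ joining $R$ to $B_0$. By Lemma \ref{l6}, $m_{B_0}=1$ and $\ord_p\lambda_{B_0}=0$. Hence \eqref{e:neck} gives $m_R\le2$, and then
\[
-2\ge\ord_p\lambda_R\ge m_{B_0}-m_R-1\ge-2 .
\]
Equality holds throughout. Therefore $m_R=2$, and $\lambda_R$ has a double pole and no zeros. The remaining assertion follows from \eqref{e:leaf}.
\end{proof}

\subsection{Counting the Bad Trees}

Call $\theta$ \emph{bad at $p$} if $C_t$ has a singularity other than a node near $p$ for all small $\zeta$. Having such a singularity is a closed analytic condition. So if $\theta$ is bad at no point, then $C_t$ is nodal for all small $\zeta\ne0$, and we are done by Lemma \ref{l5}. No tree is bad at a node of $C_0$. We pick $\theta$ uniformly at random, and we bound the probability that it is bad at each of the remaining singular points.

\subsubsection*{Cusps}
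Let $p$ be a cusp on the component $R$. By Lemma \ref{l6}, we can choose one of the four entries of $\theta$ so that changing it gives $m_R=1$ and a form $\lambda_R$ without zeros. Suppose that $\theta$ and $\theta'$ differ only in this entry and are both bad at $p$. Then $\kappa_p$ vanishes on both smoothings, so $H'-H\in(y,x^2)$. By D3, $\lambda_R$ has a zero, which is impossible. Hence the probability of being bad at $p$ is at most $2/d$. The cusps contribute at most
\begin{equation}\label{e:n1}
12/d .
\end{equation}

\subsubsection*{Tangencies, to first order}
Let $p\in A_i\cap B_j$ be a tangency. Write the two branches of $\CC$ as $y=\alpha$ and $y=\beta$, using the same coordinates for all trees, and put $\phi_\theta=\alpha-\beta$. The function $\phi_\theta(x,0)$ does not depend on $\theta$ and vanishes to order $I_p$ at $x=0$. The tree is bad at $p$ if and only if $0$ is a critical value of $\phi_\theta(\cdot,\zeta)$ for all small $\zeta$.

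By \eqref{e:vel}, $\alpha$ and $\beta$ differ from their values at $\zeta=0$ by $O(t)$ for $x\ne0$, and hence also as power series. Put
\begin{equation}
c_p(\theta)=\lim_{t\to0}\phi_\theta(0,\zeta)/t .
\end{equation}
By Lemma \ref{l2}, every critical value of $\phi_\theta$ equals $t(c_p(\theta)+o(1))$. So a tree which is bad at $p$ has $c_p(\theta)=0$.

There is an entry of $\theta$ whose change gives $m_R=1$ for exactly one of $R=A_i$ and $R=B_j$. We may take $a_1$ if $i=j=0$, take $a_i$ if $i,j\ge1$, take $b_{3-j}$ if $i=0<j$, and take $a_{3-i}$ if $j=0<i$. By Lemma \ref{l6} and \eqref{e:disp}, $c_p$ is an injective function of this entry when the other three are fixed. Therefore
\begin{equation}\label{e:first}
\operatorname{Prob}(c_p=0)\le2/d .
\end{equation}

By Lemma \ref{l1}, $A_0$ and $B_0$ have at most $d/4$ tangencies. By \eqref{e:first}, these contribute at most
\begin{equation}\label{e:n2}
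1/2 .
\end{equation}

\subsubsection*{Tangencies, to second order}
Now suppose that $(i,j)\ne(0,0)$. After exchanging the two pencils if necessary, we may assume that $j\ge1$. After exchanging $A_1$ and $A_2$ if necessary, we may assume that $i\le1$. By Lemma \ref{l6}, $c_p$ does not depend on $a_2$.

Fix $a_1,b_1,b_2$. Consider the trees with these entries and with a given system of signs, and let $\theta_0$ be one of them. By Lemma \ref{l7} and \eqref{e:disp}, any two of them satisfy
\[
\phi_{\theta'}-\phi_\theta=t^2\cdot(\text{unit}).
\]
So $\phi_\theta=\phi_{\theta_0}+t^2\psi_\theta$, where the numbers $\psi_\theta(0,0)$ are pairwise distinct. If $\theta$ is bad at $p$, then by Lemma \ref{l2} the function $\phi_{\theta_0}$ has a critical value equal to $-t^2(\psi_\theta(0,0)+o(1))$. For small $t$, different trees give different critical values. Since $\phi_{\theta_0}$ has at most $I_p-1$ critical values, at most $I_p-1$ of these trees are bad at $p$.

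Thus for each $(a_1,b_1,b_2)$, at most $64(I_p-1)$ values of $a_2$ are bad at $p$, and none is bad unless $c_p=0$. By \eqref{e:first}, the probability of being bad at $p$ is at most
\[
\frac2d\cdot\frac{64(I_p-1)}{d/2}=\frac{256(I_p-1)}{d^2}.
\]
Over the eight pairs $(i,j)\ne(0,0)$, the numbers $I_p-1$ add up to at most $8d$. So these tangencies contribute at most
\begin{equation}\label{e:n3}
2048/d .
\end{equation}

Adding \eqref{e:n1}, \eqref{e:n2} and \eqref{e:n3}, we find that a random tree is bad somewhere with probability at most
\[
\frac12+\frac{2060}{d}<1 .
\]
So some tree is bad at no point, and Proposition \ref{p2} is proved.

\section{Proof of Proposition \ref{p1}}\label{s5}

The fibers of $\CX$ with extra divisor classes are dense \cite{O}, and Tayou \cite{T} proved equidistribution results for the elliptic ones. The additional point here is condition (2) of Definition \ref{d1}. A fiber on which an isotropic class becomes algebraic may acquire other classes at the same time, and these could break up the pencil. We show by counting that this is rare.

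Fix a positive integer $l$. We will find split fibers of arbitrarily large level divisible by $l$, as needed for Corollary \ref{c1}.

\subsection{Isotropic Classes}

Put $e=L^2$, and let
\[
N=\{x\in\Lambda: x\cdot\sigma_t=0\text{ for all }t\}\quad\text{and}\quad T=N^\perp .
\]
The lattice $N$ contains $L$, so it is nondegenerate by the Hodge index theorem. Let $\rho$ be its rank. Then $T$ has signature $(2,b)$ with $b=20-\rho$, and $b\ge1$ because the period is not constant. Every $x\in\Lambda$ decomposes as $x_N+x_T$ with $x_N\in N^\vee$ and $x_T\in T^\vee$. Fix a Euclidean norm $\|\cdot\|$ on $\Lambda_\BR$ for which $N$ and $T$ are orthogonal.

Choose $t_1\in\Delta$ at which the derivative $\dot\sigma$ is not proportional to $\sigma$. Since $\sigma\cdot\dot\sigma=0$, the vector $\dot\sigma$ is not in the span of $\sigma$ and $\bar\sigma$ there. So some $w_1\in T_\BR$ satisfies $w_1\cdot\sigma_{t_1}=0$ and $w_1\cdot\dot\sigma_{t_1}\ne0$. It has negative square, and we scale it so that $w_1^2=-e$. Then $L+w_1$ is isotropic.

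Choose a closed disk $\Delta'\subset\Delta$ around $t_1$ and a small box $\Omega\subset\Lambda_\BR$ centered at $L+w_1$ with the following properties. For every $f\in\Omega$, the function $f\cdot\sigma_t$ has exactly one zero in $\Delta'$, this zero is simple, $f\cdot L\ge e/2$, and $\|f_T\|\ge\|w_1\|/2$. We will shrink $\Omega$ once more in Lemma \ref{l9}.

For $K>0$, let $\CS(K)$ be the set of $F\in\Lambda\cap K\Omega$ such that
\begin{equation}\label{e:S}
F^2=0,\qquad F\cdot L\in le\BZ,\qquad F_T\text{ is primitive in }T^\vee .
\end{equation}

\begin{lem}\label{l8}
For any such $\Omega$ there is $c>0$ such that $\#\CS(K)\ge cK^{20}$ for all large $K$.
\end{lem}

This is a routine application of the circle method, and we give it in Appendix \ref{apdx}.

For $F\in\CS(K)$, let $t(F)\in\Delta'$ be the zero of $F\cdot\sigma_t$. Put $k=(F\cdot L)/e$ and $F'=2kL-F$. Then $k\ge K/2$ is an integer divisible by $l$, and $F'^2=0$. Both $F$ and $F'$ are divisor classes on $X_{t(F)}$, and each has at least two independent sections by Riemann--Roch. If all members of $|F|$ are integral, then distinct members are disjoint, so $|F|$ is an elliptic pencil. The same holds for $F'$.

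Call $F$ \emph{broken} if $|F|$ or $|F'|$ has a member which is not integral. It remains to show that $\CS(K)$ contains an element which is not broken when $K$ is large.

\subsection{Broken Classes Are Rare}

For $t\in\Delta'$ let
\[
P_t=\{u\in T^\vee:u\cdot\sigma_t=0\}.
\]
This lattice has rank at most $b$.

\begin{lem}\label{l9}
Suppose that $\Omega$ is small enough and $K$ is large. If $F\in\CS(K)$ is broken, then $w=F_T$ lies in a sublattice of $P_{t(F)}$ of rank two and covolume $O(K)$.
\end{lem}

\begin{proof}
Suppose that $|F|$ has a member which is not integral. Since $F^2=0$, this member has an irreducible component $R$ with $R\cdot F\le0$. Put $s=(R\cdot L)/(F\cdot L)$, so that $0<s<1$, and let $x=R-sF$. Then $x$ is orthogonal to $L$ and to $\sigma_{t(F)}$, and
\[
x^2=R^2-2s\,R\cdot F\ge-2 .
\]
The intersection form is negative definite on the real vectors orthogonal to $L$ and $\sigma_t$, uniformly for $t\in\Delta'$. So $\|x\|\le c_1$ for a constant $c_1$.

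If $R_T$ and $w$ are linearly independent, they span a sublattice of $P_{t(F)}$ of covolume $\|x_T\wedge w\|\le c_1\|w\|=O(K)$, as required.

Otherwise $R_T=qw$, and $q$ is an integer because $w$ is primitive. We have $|q-s|\le c_1/\|w\|=O(1/K)$, so $q$ is $0$ or $1$. Let $D=R$ if $q=0$, and $D=F-R$ if $q=1$. Then $D$ is a nonzero effective class in $N$. Since $\pm D=x+(s-q)F$, we have $\|D\|\le c_2$. The constant $c_2$ does not depend on $K$, and it remains valid when $\Omega$ shrinks.

Now $D\cdot(L+w_1)=D\cdot L\ge1$. So if $\Omega$ is small enough in terms of $c_2$, then $D\cdot F\ge K/2$. For $q=0$ this contradicts $R\cdot F\le0$. For $q=1$ it gives $R^2=D^2-2D\cdot F\le O(1)-K$, which contradicts $R^2\ge-2$.

The argument for $|F'|$ is the same, because $F'/K$ is close to $L-w_1$ and $F'_T=-w$.
\end{proof}

The next estimate is of the same kind as the lattice point estimates in \cite{SSTT}, though much simpler.

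\begin{lem}\label{l10}
The number of vectors $w=F_T$ with $F\in\CS(K)$ broken is $O(K^{b+1})$. It is $o(K^{b+1})$ if $b\ge3$.
\end{lem}

\begin{proof}
The functions $u\cdot\sigma_t$ with $u\in T_\BC$ form a finite-dimensional space. By the compactness of its unit sphere and Hurwitz's theorem, its nonzero members have a bounded number of zeros in $\Delta'$. A nonzero $u\in T^\vee$ gives a nonzero member, by the definition of $N$. Let $n_t(Y)$ be the number of nonzero vectors of length at most $Y$ in $P_t$. It follows that
\begin{equation}\label{e:sum}
\sum_{t\in\Delta'}n_t(Y)=O(Y^{b+2})\quad\text{for }Y\ge1 .
\end{equation}

Let $1\le Y\le K$. In dimension at most $b$, a ball of radius $O(K)$ is covered by $O((K/Y)^b)$ sets of diameter $Y$. Each of these sets contains at most $n_t(Y)+1$ points of $P_t$. So by \eqref{e:sum}, the lattices $P_t$ with $n_t(Y)>0$ contain in total
\begin{equation}\label{e:short}
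O(K^bY^2)
\end{equation}
vectors of length $O(K)$. If $F$ is broken, then $P_{t(F)}$ has a nonzero vector of length $O(K^{1/2})$, by Lemma \ref{l9} and Minkowski's theorem. Taking $Y$ of this size in \eqref{e:short} proves the first assertion.

For the second assertion take $Y=K^{1/2-\varepsilon}$ with $\varepsilon=1/200$. By \eqref{e:short}, the points $t$ with $n_t(Y)>0$ account for $O(K^{b+1-2\varepsilon})$ vectors $w$.

Consider the remaining points $t=t(F)$ with $F$ broken. By \eqref{e:sum} there are $O(K^{(b+2)/2})$ of them. For each one, distinct vectors of $P_t$ are at distance more than $Y$. A sublattice as in Lemma \ref{l9} has a basis whose lengths have product $O(K)$, so both lengths are $O(K/Y)$. The lattice $P_t$ has $O((K/Y^2)^b)$ vectors of that length, and hence $O(K^{4b\varepsilon})$ such sublattices. Each sublattice contains $O((K/Y)^2)=O(K^{1+2\varepsilon})$ vectors of length $O(K)$. Altogether these points account for
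\[
O\bigl(K^{b/2+2+(4b+2)\varepsilon}\bigr)
\]
vectors $w$. For $3\le b\le19$ we have $b/2+2\le b+1/2$ and $(4b+2)\varepsilon<1/2$. So this is $o(K^{b+1})$.
\end{proof}

Once $w=F_T$ is given, $F_N$ is a vector of length $O(K)$ in $N^\vee$ with $F_N^2=-w^2$. There are $O(K^{\rho-1})$ such vectors for every $\rho$, and $O(K^{\rho-2})$ if $\rho\ge5$, by Q1 of Appendix \ref{apdx}. If $\rho\ge5$, the number of broken classes is therefore $O(K^{b+1+\rho-2})=O(K^{19})$. If $\rho\le4$, then $b\ge16$, and the number is $o(K^{b+1+\rho-1})=o(K^{20})$.

By Lemma \ref{l8}, for every large $K$ some $F\in\CS(K)$ is not broken. The fiber $X_{t(F)}$ is then split, of a level $k\ge K/2$ divisible by $l$. This proves Proposition \ref{p1}, and with it Theorem \ref{t1} and Corollary \ref{c1}.

\begin{rem}\label{r1}
To remove the exceptional set, one would like to replace $\Delta$ by the ring of integers of a number field, as in \cite{BHT} and \cite{LL}, and to use the jumps of the Picard number found in \cite{SSTT}. Our argument does not carry over as it stands. For one thing, \eqref{e:sum} rests on a uniform bound for the zeros of $u\cdot\sigma_t$, counted with multiplicity, and we know of no arithmetic substitute for it. For another, Lemmas \ref{l1} and \ref{l2} are proved only over $\BC$.
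\end{rem}

\appendix

\section{Counting Isotropic Vectors}\label{apdx}

We prove Lemma \ref{l8}. We use two classical consequences of the Hardy--Littlewood method (see \cite{Bi}, and \cite{Sk} for congruence conditions). Let $\Gamma$ be a lattice of rank $r\ge5$ with a nondegenerate rational quadratic form.
\begin{enumerate}
\item[Q1.] For $K\ge1$, the number of vectors of $\Gamma$ of length at most $K$ with a given square is $O(K^{r-2})$, uniformly in that square.
\item[Q2.] Suppose that $\Gamma$ has a nonzero isotropic vector, and let $\Omega$ be a small box centered at a nonzero isotropic vector of $\Gamma_\BR$. Then the number of isotropic vectors in $\Gamma\cap K\Omega$ is asymptotic to a positive multiple of $K^{r-2}$. If compact open sets $W_p\subset\Gamma\otimes\BZ_p$ are given for finitely many primes $p$, then the proportion of these vectors which lie in every $W_p$ tends to a product $\prod\mu_p$. Here $\mu_p$ depends only on $W_p$, and it is positive if $W_p$ contains a nonzero isotropic vector.
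\end{enumerate}

We apply Q2 to $\Lambda$, with
\[
W_p=\{F\in\Lambda\otimes\BZ_p:\ F\cdot L\in le\BZ_p\text{ and }F\cdot T\not\subset p\BZ_p\}.
\]
An isotropic vector of $\Lambda\cap K\Omega$ belongs to $\CS(K)$ if and only if it lies in $W_p$ for every prime $p$.

First we check that $\mu_p>0$ for every $p$. The lattice $L^\perp$ has a hyperbolic plane as an orthogonal summand \cite[Chapter 14]{H}, so it is generated by isotropic vectors. Its image in $\Lambda/p\Lambda$ is a hyperplane, whose orthogonal complement is a line. The image of $T$ has dimension $b+2\ge3$, so it is not contained in this line. Hence some isotropic $F\in L^\perp$ satisfies $F\cdot T\not\subset p\BZ$, and this vector lies in $W_p$.

Next we bound the number of isotropic $F\in\Lambda\cap K\Omega$ with $F_T\in pT^\vee$. Since $F_T\ne0$, there are none unless $p=O(K)$. If $\rho\ge5$, we choose $F_T$ first and apply Q1 to $F_N$. This gives $O((K/p)^{b+2}K^{\rho-2})$ vectors. If $\rho\le4$, we choose $F_N$ first and apply Q1 to $F_T/p$. This gives $O(K^\rho(K/p)^b)$ vectors, where $b\ge16$. In both cases the number is
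\begin{equation}\label{e:tail}
O(K^{20}/p^3),
\end{equation}
uniformly in $p$.

Letting $K\to\infty$ in \eqref{e:tail}, we see that $\mu_p=1-O(p^{-3})$ for $p\nmid le$. So the product $\mu=\prod_p\mu_p$ over all primes is positive. Now impose the conditions $W_p$ for $p\le p_0$ by Q2, where $p_0\ge le$, and use \eqref{e:tail} for the larger primes. As $K\to\infty$, the proportion of isotropic vectors of $\Lambda\cap K\Omega$ which lie in $\CS(K)$ has lower limit at least $\mu-O(p_0^{-2})$. This is positive for large $p_0$, and Lemma \ref{l8} follows.

\end{document}
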